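\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\W}{\mathcal W}
\newcommand{\hW}{\widehat{\mathcal W}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\conorm}{\mathbf m}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\title{Ergodicity of partially hyperbolic systems\\ with leafwise center bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burns and Wilkinson proved that an essentially accessible, volume preserving, $C^2$ partially hyperbolic diffeomorphism has the Kolmogorov property if all of its orbits are center bunched. We prove the same conclusion assuming only forward bunching at a dense set of points in each unstable leaf, and backward bunching at a dense set of points in each stable leaf. These sets are not required to have positive volume. The new hypothesis is $C^1$ open. It holds if the Gibbs $u$- and $s$-states are bunched on average, and it holds for a skew product that is bunched over one periodic orbit.
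\end{abstract}

\section*{Introduction}

The Hopf argument reduces ergodicity to a question about sets that are saturated, up to measure zero, by stable leaves and also by unstable leaves. For an Anosov system the question is answered by absolute continuity. When there is a center direction, one must also control the way in which the two foliations distort small balls. Center bunching provides this control along every path made of stable and unstable arcs. We show that it suffices to control a much smaller collection of paths.

Let $M$ be a closed $d$-manifold, and write $\conorm(L)=\|L^{-1}\|^{-1}$. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a smooth Riemannian metric such that, at each point,
\[
\|Tf|_{E^s}\|<\min\{1,\conorm(Tf|_{E^c})\},\qquad
\max\{1,\|Tf|_{E^c}\|\}<\conorm(Tf|_{E^u}).
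\]
The bundles $E^s,E^u$ are tangent to foliations $\W^s,\W^u$. An \emph{$su$-path} is a finite concatenation of arcs in their leaves, and the \emph{accessibility class} of $x$ consists of the endpoints of the $su$-paths starting at $x$. The map $f$ is \emph{accessible} if there is only one class. It is \emph{essentially accessible} if each measurable union of classes is null or conull. It is \emph{volume preserving} if it preserves a probability measure equivalent to the Riemannian volume $m$. Pugh and Shub \cite{PS2} conjectured that, for $C^2$ volume preserving $f$, essential accessibility implies ergodicity.

Bunching is measured by the submultiplicative sequence
\[
\Theta_n(x)=\|T_xf^n|_{E^s}\|\,\frac{\|T_xf^n|_{E^c}\|}{\conorm(T_xf^n|_{E^c})}.
\]
Following Avila, Bochi and Wilkinson \cite{ABW}, call $x$ \emph{forward center bunched} if there are $\lambda<1$ and integers $0=i_0<i_1<\cdots$ with $i_{k+1}/i_k\to1$ and
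\[
\Theta_{i_{k+1}-i_k}(f^{i_k}x)\le\lambda^{i_{k+1}-i_k}\qquad(k\ge0).
\]
These points form a set $CB^+$, which is invariant and $\W^s$-saturated. The corresponding set for $f^{-1}$ is $CB^-$. The center bunching hypothesis of \cite{BW} is equivalent to $CB^+=CB^-=M$. For these facts see \cite[\S2]{ABW}.

\begin{definition}
A partially hyperbolic diffeomorphism is \emph{leafwise center bunched} if $CB^+$ is dense in each leaf of $\W^u$ and $CB^-$ is dense in each leaf of $\W^s$, in the topology of the leaf.
\end{definition}

\begin{theorem}\label{t=main}
Every $C^2$, volume preserving, essentially accessible partially hyperbolic diffeomorphism that is leafwise center bunched has the Kolmogorov property. In particular it is ergodic.
\end{theorem}

Ergodicity criteria of this type go back to Brin and Pesin \cite{BP}, Grayson, Pugh and Shub \cite{GPS}, and Pugh and Shub \cite{PS2}. Burns and Wilkinson \cite{BW} proved Theorem~\ref{t=main} when $CB^\pm=M$. The closest later result is \cite[Corollary C]{ABW}. It assumes that $CB^+\cap CB^-$ has full volume, and that almost every pair of points is joined by an $su$-path all of whose corners lie in this set. Theorem~\ref{t=main} places no condition on the corners.

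Other results avoid global bunching by perturbing $f$ or by adding hypotheses of a different kind. Avila, Crovisier and Wilkinson \cite{ACW} proved $C^1$ density of stable ergodicity. Cooper \cite{Co} treats two-dimensional centers under one-sided bunching and expansion on average. As reported in \cite{RH}, Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson have announced the Kolmogorov property for a $C^r$ open and dense set of stably accessible maps. They use a quantitative form of accessibility to compare densities at successive scales. We also work at successive scales, but accessibility is used only qualitatively.

Leafwise center bunching can be checked without understanding most orbits.

\begin{proposition}\label{p=criteria}
Leafwise center bunching is a $C^1$ open condition among $C^2$ partially hyperbolic diffeomorphisms. It holds in each of the following cases.
\begin{enumerate}
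\item The Lyapunov exponents satisfy $\lambda^c_{\max}-\lambda^c_{\min}<-\lambda^s_{\max}$ for every ergodic Gibbs $u$-state, and $\lambda^c_{\max}-\lambda^c_{\min}<\lambda^u_{\min}$ for every ergodic Gibbs $s$-state.
\item The map $f$ is a skew product over a topologically mixing Anosov diffeomorphism, $E^c$ is tangent to the fibers, and one periodic fiber lies in $CB^+\cap CB^-$.
\item The foliations $\W^s,\W^u$ are minimal, $E^c$ is contracted along one periodic orbit, and $E^c$ is expanded along another.
\end{enumerate}
\end{proposition}

Thus the Pugh--Shub conjecture holds in these three cases. Moreover, a map as in Theorem~\ref{t=main} that is stably accessible is stably ergodic.

For an explicit example, let $f_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^2$, let $\varphi:\T^2\to\T^2$ be $C^2$, and define a map of $\T^2\times\T^2$ by
\[
f_{\lambda,\varphi}(x,y)=(f_0x,\;g_\lambda(y)+\varphi(x)),\qquad
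g_\lambda(z,w)=\Bigl(z+w,\;w+\tfrac{\lambda}{2\pi}\sin2\pi(z+w)\Bigr).
\]
Shub and Wilkinson \cite{SW} constructed stably accessible families of this form. These are center bunched only for $|\lambda|<1$, and in the arXiv version of \cite{BW} it is left open whether any member with $|\lambda|\ge1$ is ergodic.

\begin{corollary}\label{c=example}
If $\lambda_0=\pm1$ and $f_{\lambda_0,\varphi}$ is stably accessible, then $f_{\lambda,\varphi}$ is stably ergodic for all $\lambda$ in a neighborhood of $\lambda_0$.
\end{corollary}

We do not settle the conjecture with no bunching hypothesis at all. Nor do we answer the question in \cite{ABW} of whether bunching almost everywhere suffices, since our proof needs bunched points in every leaf.

The proof has two parts. First, we replace a short stable arc by an infinite staircase whose steps are pushed onto bunched leaves. Domination alone controls the short connecting arcs that this creates, until we reach a scale at which they too are replaced. The staircases depend continuously on the arc, and they carry density points to density points, but they end at slightly wrong places. The second part uses dimension theory to show that this error does not matter.

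Section~\ref{s=main} reduces Theorem~\ref{t=main} to two propositions, one for each part. The first is proved in Sections~\ref{s=legs}--\ref{s=stairs} and the second in Section~\ref{s=membranes}.

\section{Preliminaries}

\subsection{Notational conventions}

Throughout, $f$ is $C^2$ and partially hyperbolic. We write $x_k=f^k(x)$ and, for a positive function $\alpha$, $\alpha_k(x)=\alpha(x_0)\cdots\alpha(x_{k-1})$. Other sequences of points carry superscripts. The constants denoted by $C$, or implicit in $O(\cdot)$ and $\asymp$, do not depend on points, times or scales. The ball of radius $\delta$ about $x$ in its $\W^a$-leaf is $\W^a(x,\delta)$. We set $m(A:E)=m(A\cap E)/m(E)$.

Embed $M$ isometrically in a Euclidean space. Extend $f$ to a compactly supported $C^2$ map of this space that is constant on the normal fibers near $M$, and let $Df$ be its derivative. For $a=s,c,u$, let $\pi^a_x$ be orthogonal projection to $T_xM$ followed by projection to $E^a(x)$ along the splitting. Put $\bar\pi^s=I-\pi^c-\pi^u$. All of these projections commute with $Df$.

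\subsection{Leafwise center bunching}

\begin{lemma}\label{l=uniform}
The following are equivalent.
\begin{enumerate}
\item[(a)] $CB^+$ is dense in each unstable leaf.
\item[(b)] For every $x$ there are $n\ge1$ and $z$ such that the disk $f^{-n}\overline{\W^u(z,1)}$ lies in $\W^u(x,1)$, and $\Theta_n<1/2$ on this disk.
\item[(c)] For all large $N$, every $\W^u(x,1)$ contains a point $y$ with $\Theta_N(y_j)\le1/4$ for all $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). Take $y\in CB^+\cap\W^u(x,1/2)$, with associated data $\lambda$ and $(i_k)$. Let $n=i_K$ with $K$ large, and let $z=y_n$. The blocks $[i_k,i_{k+1}]\subset[0,n]$ have length $o(n)$. Fix a small $e>0$. If $y'\in f^{-n}\overline{\W^u(z,1)}$, then $|y'_j-y_j|$ is exponentially small in $n$ for $j\le(1-e)n$. The function $\log\Theta_l$ is H\"older, with a fixed exponent and with constant at most $C^l$. Comparing $y'$ with $y$ block by block gives
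\[
\log\Theta_n(y')\le(1-2e)n\log\lambda+1+Cen .
\]
This proves (b).

Assume (b). For fixed $n$ the condition is open in $x$, so by compactness we may take $n\le n_0$. Applying (b) repeatedly gives nested disks. The orbit of their common point $y$ splits into blocks of length at most $n_0$, on each of which $\Theta<1/2$. Hence $\Theta_N(y_j)\le C2^{-N/n_0}$, which gives (c).

The points in (c) belong to the invariant set $CB^+$, and $f$ expands unstable leaves. So (c) implies (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=criteria}]
We treat $CB^+$; the other half is symmetric. Condition (b) with $n\le n_0$ is $C^1$ open, because the bundles and the unstable disks depend continuously on $f$.

In case 1 we use three facts from \cite[\S11.2]{BDV}. The Gibbs $u$-states form a compact set. Their ergodic components are Gibbs $u$-states. For Lebesgue almost every point $y$ of any unstable disk, all limits of the empirical measures of $y$ are Gibbs $u$-states. By compactness and subadditivity there is one $N$ with $\int\log\Theta_N\,d\mu<0$ for all Gibbs $u$-states $\mu$. Subadditivity also gives
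\[
\log\Theta_n\le C+\frac1N\sum_{j<n}\log\Theta_N\circ f^j .
\]
The right side tends to $-\infty$ at $y$, and its oscillation on $f^{-n}\overline{\W^u(y_n,1)}$ is bounded. Thus (b) holds.

In cases 2 and 3, $CB^+$ contains an immersed manifold without boundary that is transverse to $\W^u$ and meets every unstable leaf. In case 2 it is the $\W^s$-saturate of the periodic fiber. In case 3 it is the local stable manifold, of dimension $\dim(E^s\oplus E^c)$, of a point on the first periodic orbit. By compactness it meets all unstable disks of some fixed radius. Invariance of $CB^+$ now gives (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c=example}]
By Theorem~\ref{t=main} and openness, it suffices to verify case 1 for $f=f_{\lambda_0,\varphi}$. The strong exponents are $\pm\log\mu$, where $\mu+\mu^{-1}=7$. With $k=\lambda_0\cos2\pi(z+w)$ we have
\[
\|Dg_{\lambda_0}\|^2+\|Dg_{\lambda_0}\|^{-2}=2+k^2+(1+k)^2\le7 .
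\]
So $\|Dg_{\lambda_0}\|^2\le\mu$, with equality only on $S=\{k=1\}$. A Gibbs state that violates case 1 is therefore supported in $S\cap f^{-1}S$. This set is a smooth graph over the base: on it $z+w$ is constant and $w=-\varphi_1(x)-\varphi_2(x)$. The support contains a strong leaf, so it projects onto the base and equals the graph. On this invariant graph $f$ is smoothly conjugate to $f_0$, so the graph is tangent to $E^s\oplus E^u$. This contradicts accessibility.
\end{proof}

\subsection{Adapted functions}

From now on $f$ is leafwise center bunched. What we prove in Sections~\ref{s=legs}--\ref{s=membranes} concerns only the foliations, so we may replace $f$ by a high iterate. We can then assume that Lemma~\ref{l=uniform}(c) holds with $N=1$, and that $\|Tf|_{E^s}\|\le\conorm(Tf|_{E^c})/4$. Choose smooth functions with
\begin{gather*}
\|Tf|_{E^s}\|<\nu<\min\{1,\gamma\},\qquad\gamma<\conorm(Tf|_{E^c}),\\
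\max\{1,\|Tf|_{E^c}\|\}<\Gamma<\hat\nu^{-1}<\conorm(Tf|_{E^u}),
\end{gather*}
such that $\nu\Gamma/\gamma\le1/2$ wherever $\Theta_1\le1/4$. Fix $\eta>0$ so small that $\Gamma^\eta\le2$, $\hat\nu\le\Gamma^{-1-\eta}$ and $\nu<\gamma\Gamma^{-\eta}$. Put
\[
\omega=\gamma\Gamma^{-\eta},\qquad\beta=\nu\Gamma/\omega .
\]
Then $\nu<\omega<\gamma$, and $\beta\le1$ wherever $\Theta_1\le1/4$. Consequently, for each $\delta>0$,
\begin{equation}\label{e=good}
\text{every disk $\W^u(x,\delta)$ contains a point $y$ with }\sup_{k\ge0}\beta_k(y)\le C(\delta).
\end{equation}
We make the analogous choices for $f^{-1}$. Each definition and statement below then has a counterpart with $s$ and $u$ interchanged.

Say that $z$ \emph{$r$-follows} $x$ if $|z_k-x_k|\le r\Gamma_k(x)$ for all $k\ge0$. Let $n(x,r)$ be the least $n$ with $r\Gamma_n(x)\ge1$. Since $M$ is bounded, the inequalities for $k\le n(x,r)$ already imply that $z$ $Cr$-follows $x$.

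We use the usual distortion estimates. For positive H\"older $\alpha$, we have $\alpha_k(z)\asymp\alpha_k(x)$ for $k\le n(x,r)$ if $z$ $O(r)$-follows $x$. The same holds for all $k$ if $z$ is in the local stable leaf of $x$. In both cases the distances $|z_k-x_k|$ are dominated by a geometric progression.

\subsection{Local leaves and plaques}

The following facts are standard \cite{HPS,PSW}. The leaves of $\W^s$ are uniformly $C^2$, and every $C^1$ curve tangent to $E^s$ lies in a leaf. The three bundles are $\theta$-H\"older for some $\theta\in(0,1)$. Fix a small $\delta_0$ and write $\W^s_{loc}(z)=\W^s(z,\delta_0)$. For $x$ near $z$, the projection $\pi^s_x$ is a uniformly bi-Lipschitz chart on $\W^s_{loc}(z)$, whose inverse is $\theta$-H\"older in $z$. Inside $B(x,\rho)$, local stable leaves are graphs of slope $O(\rho^\theta)$ over $E^s(x)$.

The plaque family theorem \cite[Theorem 5.5]{HPS} gives a continuous, locally invariant family of $C^1$ disks $\hW^{cs}(x)$, tangent to $E^s\oplus E^c$ at $x$. Taking the disks small, every $z\in\hW^{cs}(x)$ $C|z-x|$-follows $x$.

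For $z$ near $x$ define two points, both continuous in $(z,x)$:
\[
[z,x]=\W^u_{loc}(z)\cap\hW^{cs}(x),\qquad
\langle z,x\rangle=\text{the point $z'\in\W^s_{loc}(z)$ with $\pi^s_x(z'-x)=0$.}
\]
Then
\begin{equation}\label{e=bracket}
|[z,x]-x|\le C|z-x|,\qquad|\pi^a_x([z,x]-z)|\le C|z-x|^{1+\theta}\quad(a=s,c).
\end{equation}

\subsection{Absolute continuity and saturated sets}

A measurable set is \emph{essentially $\W^a$-saturated} if it agrees, up to a null set, with a measurable union of $\W^a$-leaves. It is \emph{bi essentially saturated} if this holds for both $a=s$ and $a=u$.

Stable holonomies are absolutely continuous, with Jacobians given by the usual infinite product; see \cite{BP,PS1} and \cite[\S8.6]{BaP}. Hence, in a foliation box, $m$ disintegrates into measures $\varrho\,dm_W$ on the local stable leaves $W$, where $m_W$ is leaf volume and
\[
\frac{\varrho(z')}{\varrho(z)}=H(z,z')=\prod_{k\ge0}\frac{J(z_k)}{J(z'_k)},\qquad J=\frac{\Jac Tf}{\Jac Tf|_{E^s}} .
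\]
The $k$th factor is exponentially close to $1$, and its H\"older constant grows at most exponentially. So $H$ is H\"older, and we decrease $\theta$ to make it $\theta$-H\"older. Integrating over the leaves gives the following.

\begin{lemma}\label{l=fubini}
Let $x,x'$ be nearby points in a leaf of $\W^a$, and let $E\subset B(x,\rho)$ and $E'\subset B(x',\rho)$ be measurable. Suppose that $m_W(E')=(1+O(e))\,V\,m_W(E)$ for every local leaf $W$, with $V$ independent of $W$. Then every essentially $\W^a$-saturated set $A$, including $A=M$, satisfies
\[
m(A\cap E')=\bigl(1+O(e+\rho^\theta)\bigr)\,V\,H(x,x')\,m(A\cap E).
\]
\end{lemma}

\section{The main theorem}\label{s=main}

As in \cite{BW}, ergodicity comes from a statement about density points, which does not require an invariant volume.

\begin{theorem}\label{t=density}
Let $f$ be $C^2$, partially hyperbolic and leafwise center bunched. Then the Lebesgue density points of any bi essentially saturated set form a union of accessibility classes.
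\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t=main}]
Every set $A$ in the Pinsker algebra is bi essentially saturated \cite[Proposition 5.1]{BP}. By Theorem~\ref{t=density} and the Lebesgue density theorem, $A$ agrees up to a null set with a measurable union of accessibility classes. So $A$ is null or conull. The Pinsker algebra is therefore trivial, which is the Kolmogorov property.
\end{proof}

Let $\mathcal X$ be the set of vector fields obtained by projecting a constant vector of the ambient space orthogonally to $E^s$, or to $E^u$. A field $X\in\mathcal X$ is H\"older on $M$ and $C^1$ along the corresponding leaves. Its integral curves lie in leaves, so they are unique, and $X$ generates a continuous flow $\phi^t_X$. The points $\phi^1_X(x)$ with $X$ small fill a neighborhood of $x$ in each of its two leaves. Hence the orbits of the group $G$ generated by the maps $\phi^1_X$ are the accessibility classes.

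\begin{proposition}\label{p=approx}
There is $\sigma\in(0,\theta)$ with the following property. For each $X\in\mathcal X$ and each sufficiently small $\ell>0$, there is a continuous map $\psi:M\times[0,\ell]\to M$ such that, with $C$ independent of $\ell$:
\begin{enumerate}
\item $\psi(p,0)=p$ and $|\psi(p,t)-\phi_X^t(p)|\le C\ell^{1+\sigma}$;
\item $\psi(p,t)$ is a limit of endpoints of $su$-paths that start at $p$ and lie in $B(p,C\ell^\theta)$;
\item if $p$ is a density point of a bi essentially saturated set, then so is $\psi(p,t)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p=top}
Suppose that continuous maps $\psi$ with properties 1 and 2 are given for all $X\in\mathcal X$ and all small $\ell$. If a set $\cD\subset M$ satisfies $\psi(\cD\times[0,\ell])\subset\cD$ for all of them, then $\cD$ is a union of accessibility classes.
\end{proposition}

Theorem~\ref{t=density} follows by taking $\cD$ to be the set of density points.

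\section{Tame legs}\label{s=legs}

Fix $\ell_0\ll\delta_0$. A \emph{stable leg} is a pair $(x,x')$ with $x'\in\W^s_{loc}(x)$ whose \emph{length} $|x-x'|$ is at most $\ell_0$. For $0<r<1$ let
\[
L_r(x)=\sup_{k\ge0}\,\min\bigl\{\beta_k(x),\;r^{-1}(\nu/\omega)_k(x)\bigr\}.
\]
Since $\nu/\omega<1$ and $\beta=\Gamma\nu/\omega$, this function is continuous in $x$ and nonincreasing in $r$, and
\[
1\le L_r\le1/r,\qquad L_r(x)\asymp\max_{k\le n(x,r)}\beta_k(x).
\]
The distortion estimates give
\begin{equation}\label{e=Lstable}
L_r(z)\le CL_r(x)\quad\text{if $z\in\W^s_{loc}(x)$, or if $z$ $O(r)$-follows $x$.}
\end{equation}

\begin{definition}
A stable leg $(x,x')$ is \emph{$(r,Q)$-tame} if $|x-x'|\,L_r(x)\le Q$.
\end{definition}

Every leg of length at most $Qr$ is $(r,Q)$-tame, whatever its orbit does. This consequence of domination is what will control the connecting arcs in our staircases.

Let $c>0$ be a small constant, to be fixed in the next proof. The \emph{linear holonomy at scale $\rho$} is the endomorphism of the ambient space
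\[
\Lambda_\rho(x,x')=(T_{x'}f^j|_{E^c})^{-1}\,\pi^c_{x'_j}\,Df^j(x)\,\pi^c_x,\qquad j=\lceil c\log(1/\rho)\rceil .
\]
Note that $\Lambda_\rho(x,x)=\pi^c_x$.

The lemmas of this section and the next hold for suitable constants $\kappa,\eps>0$, all sufficiently small $r$, and all
\[
1\le Q\le r^{-\eps},\qquad r^2\le\rho\le r .
\]
They remain true when $\kappa$ or $\eps$ is decreased, and we decrease these constants finitely many times.

\begin{lemma}\label{l=linear}
Let $(x,x')$ be an $(r,Q)$-tame stable leg. Suppose that $z$ $Qr$-follows $x$, that $z'\in\W^s_{loc}(z)$, and that $|\pi^s_{x'}(z'-x')|\le Qr$. Then $z'$ $CQ^2r$-follows $x'$, and
\[
\bigl|(I-\pi^s_{x'})(z'-x')-\Lambda_\rho(x,x')(z-x)\bigr|\le r^{1+\kappa}.
\]
\end{lemma}

\begin{proof}
Let $n=n(x,Qr)$ and $\ell=|x-x'|+Qr$. We evaluate cocycles at $x$; up to time $n$ their values at $x'$ and $z$ are comparable. Put
\[
v_k=z_k-x_k,\qquad v'_k=z'_k-x'_k,\qquad w_k=v'_k-v_k .
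\]
Since $|\pi^s_{x'}(z'-z)|\le C\ell$, we have $|z'-z|\le C\ell$. So for $k\le n$ the quantities $|x'_k-x_k|$, $|z'_k-z_k|$ and $|w_k|$ are at most $C\ell\nu_k$. Also $\ell L_{Qr}(x)\le Q+1$, which gives
\begin{equation}\label{e=tame}
\ell\,\nu_k\Gamma_k\le CQ\,\omega_k\qquad(k\le n).
\end{equation}

Let $W=\max_{k\le n}|w_k|/\omega_k$ and $F=Q^2r+\ell W$. Write
\[
w_{k+1}=\bigl(f(x'_k+v_k+w_k)-f(x'_k+v_k)\bigr)+\bigl(f(x'_k+v_k)-f(x'_k)-f(x_k+v_k)+f(x_k)\bigr).
\]
Since $f$ is $C^2$, this shows that $w_{k+1}=Df(x'_k)w_k+e_k$, where by \eqref{e=tame}
\[
|e_k|\le C\ell\nu_k(|v_k|+|w_k|)\le CF\omega_k .
\]
At time $n$, \eqref{e=tame} gives $|w_n|\le CQ\omega_n/\Gamma_n\le CF\omega_n$. At time $0$ we have $|\bar\pi^s_{x'}w_0|\le CF$, by the hypothesis on $z'$ and because the normal component of $v'_0$ is $O(|v'_0|^2)$.

Solve the recurrence forward for the $\bar\pi^s$ component and backward for the $(\pi^c+\pi^u)$ component. Using $\nu<\omega<\gamma$, we obtain
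\[
|w_k|\le CF\Bigl(\nu_k+\sum_{i<k}\frac{\nu_k}{\nu_i}\,\omega_i+\sum_{i=k}^n\frac{\gamma_k}{\gamma_i}\,\omega_i\Bigr)\le CF\omega_k .
\]
Thus $W\le C(Q^2r+\ell W)$. If $\ell_0$ is small enough, it follows that
\begin{equation}\label{e=w}
|w_k|\le CQ^2r\,\omega_k\qquad(k\le n).
\end{equation}
As $\omega<\Gamma$, this proves the first assertion.

For a small constant $c_1>0$, the integer $k_1=\lfloor c_1\log(1/r)\rfloor$ is less than $n$, and Taylor's formula gives
\[
v_k=Df^k(x)v_0+O(r^{3/2}),\qquad v'_k=Df^k(x')v'_0+O(r^{3/2})\qquad(k\le k_1).
\]
Taking unstable components at time $k_1$, we find that for some $\kappa_1\in(0,1/2)$
\[
|\pi^u_xv_0|+|\pi^u_{x'}v'_0|\le CQ^2r\,(\hat\nu\Gamma)_{k_1}\le r^{1+\kappa_1}.
\]

Choose $c$ so small that the integer $j$ in the definition of $\Lambda_\rho$ is less than $k_1$. Then
\[
Df^j(x')v'_0=Df^j(x)v_0+w_j+O(r^{3/2}).
\]
Apply $(T_{x'}f^j|_{E^c})^{-1}\pi^c_{x'_j}$, which has norm at most $C/\gamma_j$, and split $v_0$ into its components. By \eqref{e=w},
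\[
|\pi^c_{x'}v'_0-\Lambda_\rho v_0|\le CQr\,(\nu/\gamma)_j+CQ^2r\,\Gamma_j^{-\eta}+C^jr^{1+\kappa_1}.
\]
For small $c$, and then small $\eps$, each term is at most $r$ times a positive power of $r$. The unstable and normal components of $v'_0$ have already been estimated.
\end{proof}

\begin{lemma}\label{l=cocycle}
\begin{enumerate}
\item[(a)] Moving $x$ and $x'$ by at most $r$ changes $\Lambda_\rho(x,x')$ by at most $r^\kappa$.
\item[(b)] If $(x,x')$ is $(r,Q)$-tame, then $\|\Lambda_\rho(x,x')-\Lambda_r(x,x')\|\le r^\kappa$. Moreover $\Lambda_\rho(x,x'):E^c(x)\to E^c(x')$ and its inverse have norm at most $CQ^2$.
\item[(c)] If $(x,x')$, $(x',x'')$ and $(x,x'')$ are $(r,Q)$-tame stable legs, then
\[
\|\Lambda_r(x',x'')\Lambda_r(x,x')-\Lambda_r(x,x'')\|\le r^\kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Lambda_\rho$ is $\theta$-H\"older with constant $C^j$. This gives (a) if $c$ is small.

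Each $v\in E^c(x)$ with $|v|=r/C$ equals $\pi^c_x(z-x)$ for some $z\in\hW^{cs}(x)$ that $r$-follows $x$. By Lemma~\ref{l=linear}, the point $z'=\langle z,x'\rangle$ satisfies
\[
z'-x'=\Lambda_\rho(x,x')v+O(r^{1+\kappa}),\qquad|z'-x'|\le CQ^2r .
\]
The point $z'$ does not depend on $\rho$. This gives (b), except for the bound on the inverse. For (c), compute $\langle z,x''\rangle=\langle z',x''\rangle$ by Lemma~\ref{l=linear} in two ways, using that $z'$ $CQ^2r$-follows $x'$. Finally, $(x',x)$ is $(r,CQ)$-tame by \eqref{e=Lstable}, so (c) with $x''=x$ bounds the inverse.
\end{proof}

\section{Julienne density}

For an ellipsoid $D\subset E^c(x)$ centered at $0$, let
\[
\Bx_r(x,D)=\{z\in B(x,\delta_0):|\pi^s_x(z-x)|\le r,\ |\pi^u_x(z-x)|\le r,\ \pi^c_x(z-x)\in D\}.
\]
The next lemma is a quantitative form of the julienne argument of \cite{GPS,PS2,BW}. We need an error that tends to zero as a power of $r$, because the number of legs in our paths will be unbounded.

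\begin{lemma}\label{l=julienne}
Let $A$ be bi essentially saturated and let $(x,x')$ be $(r,Q)$-tame. Suppose that $D$ has semiaxes in $[r/Q,Qr]$, and put $D'=\Lambda_\rho(x,x')D$. Then
\[
\bigl|m(A:\Bx_r(x,D))-m(A:\Bx_r(x',D'))\bigr|\le r^\kappa .
\]
\end{lemma}

\begin{proof}
Choose $\zeta>0$ small compared with $\theta$ and with the constants $\kappa,\eps$ of Section~\ref{s=legs}. We prove the lemma for $Q\le r^{-\zeta/4}$. Put $\tau=r^\zeta$ and $R=r/\tau$. By Lemma~\ref{l=cocycle}(b), the semiaxes of $D$ and $D'$ are at least $\tau r$ and are $o(R)$. Let $n$ be least with $R\Gamma_n(x)\ge\tau$. Then $\Gamma_n(x)\ge r^{-1/2}$, so $\nu_n(x)\le\tau^2$ if $\zeta$ is small. Below, $e$ denotes various quantities bounded by fixed positive powers of $r$, and $\approx$ means equality up to such a quantity.

For $1/2\le t\le2$ define
\begin{align*}
\Sigma^t&=\{y\in\hW^{cs}(x):|\pi^s_x(y-x)|\le tr,\ \pi^c_x(y-x)\in tD\},\\
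U^t&=\bigcup_{y\in\Sigma^t}\{z\in\W^u_{loc}(y):|\pi^u_x(z-x)|\le tr\},\\
J^t&=\bigcup_{y\in\Sigma^t}f^{-n}\{q\in\W^u_{loc}(y_n):|\pi^u_{x_n}(q-x_n)|\le t\tau\}.
\end{align*}
Define $\Sigma'^t$ and $J'^t$ in the same way from $x'$ and $D'$, with the same $n$. Points of $\Sigma^t$ $R$-follow $x$. Backward contraction along unstable leaves then gives
\begin{equation}\label{e=J}
|z_k-x_k|\le CR\,\Gamma_k(x)\le C\tau\qquad(z\in J^t,\ k\le n).
\end{equation}

\emph{From boxes to juliennes.} By \eqref{e=bracket}, $U^t$ lies between the boxes obtained from $\Bx_r(x,D)$ by multiplying $r$ and $D$ by $t-e$ and by $t+e$. By \eqref{e=J}, the Jacobian of $Tf^n|_{E^u}$ is constant on $J^t$ up to a factor $1+O(\tau^\theta)$. Hence the ratio of the volumes of the fibers of $J^t$ and $U^t$ over $y$ is independent of $y$ and $t$, up to a factor $1+O(e)$. Lemma~\ref{l=fubini} for $\W^u$ gives
\begin{equation}\label{e=UJ}
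m(A:J^1)\approx m(A:\Bx_r(x,D)),\qquad m(J^t)/m(J^1)\approx t^d .
\end{equation}
The same holds at $x'$.

\emph{Stable holonomy.} We claim that, for $1/2\le t\le1$,
\begin{equation}\label{e=incl}
z\in J^t,\quad z'\in\W^s_{loc}(z),\quad|\pi^s_{x'}(z'-x')|\le tr\quad\Longrightarrow\quad z'\in J'^{\,t+e}.
\end{equation}
By \eqref{e=J}, $z$ $(CR/\tau)$-follows $x$. So Lemma~\ref{l=linear} applies with $r^{-3\zeta}$ in place of $Q$. Together with \eqref{e=bracket}, it shows that $y'=[z',x']$ lies in $\Sigma'^{\,t+e}$. For $k\le n$, both $y'_k$ and $z'_k$ are within $C(\tau+\ell_0)\ll\delta_0$ of $x'_k$. Hence $z'_n\in\W^u_{loc}(y'_n)$. Finally $|z'_n-z_n|+|x'_n-x_n|\le C\tau^2$, so $|\pi^u_{x'_n}(z'_n-x'_n)|\le(t+e)\tau$. This proves \eqref{e=incl}.

The same implication holds for the trivial leg $(x,x)$. By Lemma~\ref{l=cocycle} it also holds with the primed and unprimed objects interchanged.

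Take the union of the local stable leaves through $J^1$. Let $E$ and $E'$ be its subsets on which $|\pi^s_x(\cdot-x)|\le r$ and $|\pi^s_{x'}(\cdot-x')|\le r$, respectively. The three versions of \eqref{e=incl} give
\[
J^1\subset E\subset J^{1+e},\qquad J'^{\,1-e}\subset E'\subset J'^{\,1+e}.
\]
The stable fibers of $E$ and $E'$ have equal volumes up to a factor $1+O(e)$. By \eqref{e=UJ} and Lemma~\ref{l=fubini} for $\W^s$,
\[
m(A:J^1)\approx m(A:E)\approx m(A:E')\approx m(A:J'^1).
\]
Another use of \eqref{e=UJ} finishes the proof.
\end{proof}

\section{Staircases}\label{s=stairs}

The bunching hypothesis is used only in the next lemma. A nearby bunched point cannot in general be chosen continuously. Instead we make $d+1$ continuous choices, at least one of which is good.

\begin{lemma}\label{l=steer}
Given $0<r'<r<1$, there are continuous maps $y^1,\dots,y^{d+1}:M\times[0,1]\to M$ and a continuous partition of unity $\chi_1,\dots,\chi_{d+1}$ on $M$ such that:
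\begin{enumerate}
\item $y^i(x,0)=x$, $\;|y^i(x,\lambda)-x|\le Cr^{1+\eta}$, and $y^i(x,\lambda)$ $Cr$-follows $x$;
\item $L_{r'}(y^i(x,1))\le CL_r(x)$ whenever $\chi_i(x)>0$.
\end{enumerate}
The constant $C$ is independent of $r$ and $r'$.
\end{lemma}

\begin{proof}
Fix $p\in M$ and let $n=n(p,r)$. By \eqref{e=good}, with a fixed $\delta\ll\delta_0$, there is $q\in\W^u(p_n,\delta)$ with $\sup_k\beta_k(q)\le C$. For $x$ near $p$, define $y=y(x,\lambda)$ by
\[
y_n\in\W^u_{loc}(x_n),\qquad\pi^u_{p_n}(y_n-x_n)=\lambda\,\pi^u_{p_n}(q-p_n).
\]
We have $r\Gamma_n(x)\asymp1$. Therefore, for $k\le n$,
\[
|y_k-x_k|\le C\hat\nu_{n-k}(x_k)\le C\bigl(r\Gamma_k(x)\bigr)^{1+\eta}.
\]
This gives property 1. Also $\beta_k(y(p,1))\le C\beta_{\min\{k,n\}}(p)\le CL_r(p)$ for all $k$. By continuity, $L_{r'}(y(x,1))\le2CL_r(x)$ on a neighborhood of $p$.

Refine the cover by these neighborhoods to a finite open cover that is a union of $d+1$ families of pairwise disjoint sets. Each set $O$ in it carries a map $y^O$ as above. Take a subordinate partition of unity $\chi_O$, and continuous cutoffs $\lambda_O:M\to[0,1]$ that are supported in $O$ and equal $1$ on the support of $\chi_O$. For $O$ in the $i$th family and $x\in O$, put $y^i(x,\lambda)=y^O(x,\lambda\lambda_O(x))$. Elsewhere put $y^i(x,\lambda)=x$. Let $\chi_i$ be the sum of the $\chi_O$ over the $i$th family.
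\end{proof}

A \emph{family of paths} is a finite sequence $x^0,\dots,x^N$ of continuous maps from a parameter space to $M$, such that each pair $(x^{i-1},x^i)$ is always a stable leg or always an unstable leg. Our paths will stay in a very small ball about $p=x^0$. We realize a stable leg $(x,x')$ by the arc $x(t)\in\W^s_{loc}(x)$, $0\le t\le1$, along which $\pi^s_p$ is affine in $t$. Unstable legs are realized in the same way.

The family is \emph{$(r,P,K)$-tame} if:
\begin{itemize}
\item $N\le P$, and every leg is $(r,P)$-tame;
\item every product of the holonomies $\Lambda_r$ of consecutive legs, as a map between center spaces, has norm and inverse norm at most $K$.
\end{itemize}
The product over all the legs is the \emph{total holonomy}. We may assume that $\kappa\le\min\{\eta,\theta\}$. Put $\sigma=\kappa/4$.

\begin{lemma}\label{l=refine}
There are $C_1>1$ and $\eps_1>0$ with the following property. Let $r$ be small and let $r'=r^{1+\sigma}$. Given an $(r,P,K)$-tame family of paths of small diameter, with $1\le P,K\le r^{-\eps_1}$, there is an $(r',C_1P,C_1P^4K)$-tame family with the same parameters and initial points such that:
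\begin{enumerate}
\item the final points differ by at most $r'$, and the total holonomies by at most $r^\sigma$;
\item each new path lies within $Cr^\theta$ of the old one, and is constant if the old one is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following consequence of telescoping. Suppose that all consecutive products of $n$ linear maps have norm at most $K'\ge1$, and that each map is perturbed by at most $e\le1/(2nK')$. Then
\begin{equation}\label{e=telescope}
\text{each consecutive product changes by at most }2nK'^2e .
\end{equation}
We take $\eps_1$ so small that each of the finitely many factors of the form $C(PK)^C$ arising below is less than $r^{-\sigma}$.

\medskip\noindent\textbf{Step 1: moving the legs.}
Consider a stable leg $(x,x')$ of length $\ell$; unstable legs are treated symmetrically. Put
\[
y^i=y^i\bigl(x,\min\{1,\ell/r'\}\bigr),\qquad t_0=0,\qquad t_i=\chi_1(x)+\dots+\chi_i(x).
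\]
Replace the leg by the $d+1$ stable legs
\[
\bigl(\langle y^i,x(t_{i-1})\rangle,\ \langle y^i,x(t_i)\rangle\bigr),\qquad1\le i\le d+1 .
\]
Every piece $(x(t),x(t'))$ of the old leg is $(r,CP)$-tame. Lemmas~\ref{l=linear}, \ref{l=cocycle}(b) and \ref{l=steer} give
\[
|\langle y^i,x(t)\rangle-x(t)|\le CP^2r^{1+\eta}+r^{1+\kappa}\le r^{1+3\sigma}.
\]
In particular the new legs have length at most $C(\ell+r')$.

Each new leg is $(r',CP)$-tame. Indeed, if $\chi_i(x)=0$, then the $i$th one has length zero. If $\ell<r'$, it has length at most $Cr'$. In the remaining case, Lemma~\ref{l=steer} and \eqref{e=Lstable} bound $L_{r'}$ at its initial point by $CL_r(x)$.

Doing this to all the legs produces a sequence of legs $(a^j,b^j)$, $1\le j\le(d+1)N$. With $b^0=x^0$, the gaps between them satisfy $|a^j-b^{j-1}|\le2r^{1+3\sigma}$.

Let $\Lambda^j=\Lambda_{r'}(a^j,b^j)$. By Lemma~\ref{l=cocycle}, a consecutive product of those $\Lambda^j$ that come from one old leg is within $CP^Cr^\kappa$ of the holonomy of the corresponding piece of that leg. A general consecutive product corresponds to a string of whole old legs and at most two pieces. By \eqref{e=telescope}, it is within $r^{3\sigma}$ of the product of their holonomies. So its norm and inverse norm between center spaces are at most $CP^4K$. The product of all the $\Lambda^j$ is within $r^{3\sigma}$ of the old total holonomy.

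\medskip\noindent\textbf{Step 2: closing the gaps.}
Put $z^0=x^0$. If $(a^j,b^j)$ is a stable leg, define
\[
\tilde a^j=[z^{j-1},a^j],\qquad z^j=\langle\tilde a^j,b^j\rangle .
\]
If it is an unstable leg, use the symmetric definitions. We show by induction that $|z^j-b^j|\le r^{1+2\sigma}$.

If this holds for all smaller indices, then $|\tilde a^j-a^j|\le Cr^{1+2\sigma}$. Hence $\tilde a^j$ $r'$-follows $a^j$. Lemma~\ref{l=linear} at scale $r'$, the estimate \eqref{e=bracket} and the bound on the gaps give
\[
z^j-b^j=\Lambda^j(z^{j-1}-b^{j-1})+O(P^2r^{1+3\sigma}).
\]
Solving this recurrence yields $|z^j-b^j|\le CP^7Kr^{1+3\sigma}\le r^{1+2\sigma}$, as required.

The new path is $z^0,\tilde a^1,z^1,\tilde a^2,\dots$. It has $2(d+1)N$ legs and depends continuously on the parameter. The connecting legs $(z^{j-1},\tilde a^j)$ have length at most $r'$, so they are $(r',1)$-tame. The legs $(\tilde a^j,z^j)$ have length at most $|a^j-b^j|+r'$, so they are $(r',CP)$-tame by \eqref{e=Lstable}.

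By Lemma~\ref{l=cocycle}(a), the holonomies of these two legs are within $r^\kappa$ of $\pi^c_{a^j}$ and $\Lambda^j$, respectively. Since $\Lambda^j\pi^c_{a^j}=\Lambda^j$, \eqref{e=telescope} gives the required bounds on the consecutive products and on the total holonomy. The final point has moved by at most $r^{1+2\sigma}+r^{1+3\sigma}\le r'$.

The endpoints of each new leg are within $r$ of those of a piece of an old leg, possibly a piece of length zero. H\"older continuity of the foliations puts the corresponding arcs within $Cr^\theta$ of each other. If the old path is constant, then every point constructed above equals $x^0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=approx}]
Let $r_0=\ell(1+\sup|X|)$. The family of one-leg paths $(p,\phi^t_X(p))$, with $(p,t)\in M\times[0,\ell]$, is $(r_0,1,2)$-tame by Lemma~\ref{l=cocycle}(a). Repeated use of Lemma~\ref{l=refine} gives $(r_j,P_j,K_j)$-tame families, with
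\[
\log(1/r_j)=(1+\sigma)^j\log(1/r_0),\qquad P_j=C_1^j,\qquad\log K_j=O(1+j^2).
\]
All of their paths lie in $B(p,C\ell^\theta)$. So if $\ell$ is small, the hypotheses of Lemma~\ref{l=refine} hold at every stage.

The final points $q^j$ converge uniformly to a limit $q=\psi(p,t)$, and $|q-q^j|\le2r_{j+1}$. This proves continuity and properties 1 and 2. The total holonomies $\Lambda^{(j)}$ stay within $Cr_0^\sigma$ of $\pi^c_p$. Hence they distort lengths in $E^c(p)$ by a factor of at most $2$.

Let $A$ be bi essentially saturated. Given a small $r$, choose $j$ with $r_j\le r<r_{j-1}$. Then $r_j\ge r^2$, the legs of the $j$th path are $(r,P_j)$-tame, and $\max\{P_j,K_j\}=r^{-o(1)}$ as $r\to0$. Let $D$ be the ball of radius $r$ in $E^c(p)$. Apply Lemma~\ref{l=julienne} to the successive legs, with $\rho=r_j$ and $Q=\max\{P_j,K_j\}$. We get
\[
\bigl|m(A:\Bx_r(p,D))-m(A:\Bx_r(q^j,\Lambda^{(j)}D))\bigr|\le P_jr^\kappa\longrightarrow0 .
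\]
The first box lies between $B(p,r/C)$ and $B(p,Cr)$. Since $|q-q^j|=o(r)$, the second lies between $B(q,r/C)$ and $B(q,Cr)$. This proves property 3.
\end{proof}

\section{Membranes}\label{s=membranes}

It remains to prove Proposition~\ref{p=top}. The idea is that a cycle of maximal dimension in a set cannot be pushed off itself within that set. The use of subsets of maximal dimension to study path connected transformation groups goes back to Gleason and Palais \cite{GP}, and Lemma~\ref{l=membrane} is a classical type of argument in Alexandroff's dimension theory.

We use covering dimension and \v Cech cohomology with integer coefficients. We need two facts \cite[Chapters III and VIII]{HW}:
\begin{itemize}
\item the dimension of a nonempty compact set $K\subset M$ is the largest $k$ such that $H^k(K,Z)\ne0$ for some closed $Z\subset K$;
\item a countable union of compact sets of dimension at most $k$ has dimension at most $k$.
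\end{itemize}

A \emph{$k$-membrane} is a compact pair $(Y,Z)$ in $M$, with a nonzero class $\alpha\in H^k(Y,Z)$ that vanishes on $(Y',Z)$ for every closed set $Y'$ with $Z\subset Y'\subsetneq Y$. Its \emph{interior} is the nonempty set $Y\setminus Z$. By continuity of \v Cech cohomology and Zorn's lemma, every compact set of dimension $k$ contains a $k$-membrane. The \emph{track} of a homotopy is its image.

\begin{lemma}\label{l=membrane}
Let $(Y,Z)$ be a $k$-membrane. Let $g_t:Y\to M$, $0\le t\le1$, be a homotopy that starts at the inclusion and whose track has dimension at most $k$. Then
\[
Y\setminus\bigcup_tg_t(Z)\subset g_1(Y).
\]
\end{lemma}

\begin{proof}
Let $T$ be the track. If the conclusion fails, there is an open set $O$ that meets $Y$ and misses both $g_1(Y)$ and $\bigcup_tg_t(Z)$. By minimality, $\alpha$ comes from $H^k(Y,Y\setminus O)$. The restriction
\[
H^k(T,T\setminus O)\to H^k(Y,Y\setminus O)
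\]
is onto, by excision and because $H^{k+1}(T,Y\cup(T\setminus O))=0$. So $\alpha$ is in the image of $g_0^*:H^k(T,T\setminus O)\to H^k(Y,Z)$. But $g_0^*=g_1^*=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=top}]
Let $\cA$ be an accessibility class that meets $\cD$. We show that $\cA\subset\cD$.

\medskip\noindent\textbf{Step 1: sheets.}
Let $k_0$ be the largest dimension of a compact subset of $\cA$. Call a $k_0$-membrane contained in $\cA$ a \emph{sheet}. The group $G$ permutes the sheets and is transitive on $\cA$. So every point of $\cA$ is interior to a sheet.

Let $(Y,Z)$ be a sheet and let $y\in Y\setminus Z$. For small $X\in\mathcal X$, Lemma~\ref{l=membrane} applied to the homotopy $\phi_X^{-t}$ shows that $\phi^1_X(y)\in Y$. Thus $Y$ contains a neighborhood of $y$ in each of its two leaves. Since $Y$ is closed,
\begin{equation}\label{e=stay}
\text{an $su$-path that starts in $Y$ and misses $Z$ stays in $Y$.}
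\end{equation}

\medskip\noindent\textbf{Step 2: approximate flows.}
Fix $X\in\mathcal X$ and write $\phi^t=\phi^t_X$. For large $n$ put $\ell=1/n$. Define a homotopy $g^n_t$, $0\le t\le1$, by
\[
g^n_0=\mathrm{id},\qquad g^n_{i\ell+t}(p)=\psi(g^n_{i\ell}(p),t)\quad(0\le t\le\ell).
\]
These maps send $\cD$ into $\cD$. By property 1,
\[
g^n_t(p)=p+\int_0^tX(g^n_s(p))\,ds+O(\ell^\sigma).
\]
The Arzel\`a--Ascoli argument and uniqueness of integral curves show that $g^n_t\to\phi^t$ uniformly on $M\times[0,1]$.

Call a set \emph{admissible} if it is a finite union of compact subsets of $\cD$, each contained in the interior of a sheet. Points of $\cA\cap\cD$ are admissible, and so are compact subsets of admissible sets. We claim:
\begin{equation}\label{e=track}
\text{if $K$ is admissible, then so is its track under $g^n$, for all large $n$.}
\end{equation}

We may assume that $K\subset Y\setminus Z$ for a single sheet $(Y,Z)$. By compactness there is $\delta>0$ such that, for all large $n$, the ball $B(g^n_t(p),\delta)$ misses $\phi^s(Z)$ whenever $p\in K$ and $|s-t|\le\ell$. Take $n$ so large that also $C\ell^\theta<\delta$.

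Suppose that $g^n_{i\ell}(p)\in\phi^{i\ell}(Y)$, as is true for $i=0$. By property 2 and \eqref{e=stay},
\[
g^n_t(p)\in\phi^{i\ell}(Y\setminus Z)\qquad\text{for }i\ell\le t\le(i+1)\ell .
\]
Now apply Lemma~\ref{l=membrane} to the sheet $\phi^{i\ell}(Y,Z)$ and the homotopy $\phi^s$, $0\le s\le\ell$. It shows that $g^n_{(i+1)\ell}(p)\in\phi^{(i+1)\ell}(Y)$. By induction the displayed inclusion holds for every $i$, which proves \eqref{e=track}.

\medskip\noindent\textbf{Step 3: reaching the true flows.}
We claim that, for each admissible $K$ and each $h\in G$, there is a homotopy $F_\lambda:K\to M$, $0\le\lambda\le1$, such that $F_0=h|_K$ and $\bigcup_{\lambda\ge\lambda_0}F_\lambda(K)$ is admissible for every $\lambda_0>0$.

For $h=\mathrm{id}$ take the constant homotopy. Given $F$ for $h$, we construct one for $\phi^1\circ h$. Let $K_i=\bigcup_{\lambda\ge1/(i+1)}F_\lambda(K)$. By \eqref{e=track}, we can choose $n_1<n_2<\cdots$ so that the track $K_i'$ of $K_i$ under $g^{n_i}$ and the track of $K'_i$ under $g^{n_{i+1}}$ are both admissible.

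Join $g^{n_i}_1\circ F_{1/i}$ to $g^{n_i}_1\circ F_{1/(i+1)}$ by varying $\lambda$. Continue to $g^{n_{i+1}}_1\circ F_{1/(i+1)}$ through the maps
\[
g^{n_{i+1}}_t\circ g^{n_i}_{1-t}\circ F_{1/(i+1)},\qquad0\le t\le1 .
\]
This homotopy has admissible track, and all of its maps tend uniformly to $\phi^1\circ h$ as $i\to\infty$. Run it from parameter $1/i$ down to $1/(i+1)$. Concatenating over $i$ proves the claim.

\medskip\noindent\textbf{Step 4: conclusion.}
Let $k$ be the largest dimension of an admissible set. Take a $k$-membrane $(Y,Z)$ with $Y$ admissible, and a point $y\in Y\setminus Z$. Given $h\in G$, let $F$ be the homotopy of Step 3 for $K=Y$. Choose $\lambda_0>0$ so small that $h(y)\notin F_\lambda(Z)$ for $\lambda\le\lambda_0$.

The track of $F$ is the union of $h(Y)$ and countably many admissible sets, so it has dimension at most $k$. Apply Lemma~\ref{l=membrane} to the $k$-membrane $h(Y,Z)$ and the homotopy $F_\lambda\circ h^{-1}$, $0\le\lambda\le\lambda_0$. We obtain
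\[
h(y)\in F_{\lambda_0}(Y)\subset\cD .
\]
Since $h$ was arbitrary, $\cA=Gy\subset\cD$.
\end{proof}

\end{document}
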